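\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}\newcommand{\mf}{\mathfrak}\newcommand{\ca}{\mathcal}
\newcommand{\ep}{\epsilon}\newcommand{\De}{\Delta}\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
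\DeclareMathOperator{\U}{U}\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dep}{depth}

\begin{document}

\title{Growth exponents for the homology of orthogonal and symplectic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y(\p^\ell)$ be a principal congruence tower of compact locally symmetric spaces, attached to a special orthogonal group with discrete series or to an inner form of a symplectic group. For large split primes $\p$ and sufficiently small tame level, we determine the growth exponent of $H_k(Y(\p^\ell);\Q)$ in every degree $k$. For the noncompact spaces attached to $\SO(n,n)$ with $n$ even, we do the same for the total homology in degrees at most $k$. In degree $nj-\fl{j^2/2}$, where $1\le j\le n-2$, the homology of these spaces grows like $\vol^{2j/(2n-1)+o(1)}$. This addresses a problem of Studenmund--Tshishiku.
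\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a semisimple group over a totally real field $F$. Assume that $G_\infty=G(F\otimes\R)$ is noncompact, and let $X$ be its symmetric space. Fix a prime $\p$ of norm $q$ at which $G$ splits, and a compact open subgroup $K^\p<G(\A_f^\p)$, called the \emph{tame level}. Write $K_\ell<G(\ca O_\p)$ for the principal congruence subgroup of level $\p^\ell$, and set
\[\Ga(\p^\ell)=G(F)\cap K^\p K_\ell,\qquad Y(\p^\ell)=\Ga(\p^\ell)\bs X.\]
The volume of $Y(\p^\ell)$ has order $q^{\ell\dim G}$. Studenmund--Tshishiku \cite[Problem 1.1]{ST} ask the following.

\begin{prob}\label{prob}
How fast does $\dim H_k(Y(\p^\ell);\Q)$ grow when $k$ and $\p$ are fixed and $\ell\to\infty$?
\end{prob}

They use flat cycles to give lower bounds, for three families of groups, when $k$ is the real rank. We compute the exponent of growth in all degrees for anisotropic groups of the following types, each of absolute rank $n$.
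\begin{itemize}
\item[(B)] $G=\SO(V)$, where $V$ is a quadratic space of dimension $2n+1$.
\item[(C)] $G$ is an inner form of $\Sp_{2n}$.
\item[(D)] $G=\SO(V)$, where $\dim V=2n\ge6$ and both indices of the signature are even at each real place.
\end{itemize}
These groups have discrete series. They account for all cocompact arithmetic lattices in $\Sp(a,b)$, in $\Sp_{2n}(\R)$, and in $\SO(a,b)$ with $a+b$ odd.

The exponent is a maximum over a finite set, which we now describe. A \emph{shape} $\De=(r;d_1,\dots,d_s)$ consists of an integer $r\ge0$ and an unordered list of positive integers, its \emph{parts}, with $r+\sum d_i=n$. In type D we require $r\ne1$. Let $G_r$ be the split group of rank $r$ and of the same type as $G$, and let $\nu(\cdot)$ denote the number of positive roots. Put
\[\nu(\De)=\nu(G_r)+\sum\binom{d_i}2,\qquad u(\De)=\nu(G)-\nu(\De).\]
Let $\lambda_r$ be the partition $(2r)$, $(2r+1)$, or $(2r-1,1)$ in type B, C, or D, with $\lambda_0$ empty in types B and D. Let $n_d$ be the multiplicity of $d$ in
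\[\lambda(\De)=(d_1,d_1,\dots,d_s,d_s)\cup\lambda_r.\]
Call $d$ \emph{orthogonal} if it is even (type B) or odd (types C and D), and \emph{symplectic} otherwise. Define
\[c(\De)=\sum_{d\text{ orthogonal}}\Big\lfloor\frac{n_d^2}4\Big\rfloor+\sum_{d\text{ symplectic}}\frac{n_d(n_d+2)}4,\qquad \alpha(\De)=u(\De)+c(\De).\]
Thus $c(\De)$ is the dimension of a Borel subgroup in the centralizer of the homomorphism $\SL_2\to\widehat G$ with partition $\lambda(\De)$.

A $\theta$-stable Levi subgroup $L<G_\infty$ has shape $\De$ if, at each real place, it is the product of a real form of $G_r$ with groups $\U(a_i,b_i)$, where $a_i+b_i=d_i$. Let $X_L$ be its symmetric space and $X_L^\vee$ the simply connected compact dual. We say that $k$ is a \emph{degree} of $\De$ if, for some such $L$,
\[H^{k-R}(X_L^\vee;\Q)\ne0,\qquad R=\tfrac12(\dim X-\dim X_L).\]
Every shape is called \emph{admissible}, with two exceptions in type D. If $V$ has nontrivial discriminant, we exclude the shapes with $r=0$ and all parts even. If $n$ is odd and $G$ fails to be quasi-split at some finite place, we exclude $(0;n)$.

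\begin{mainthm}\label{thm:compact}
Let $G$ be anisotropic of type B, C, or D. The following holds for all but finitely many primes $\p$ at which $G$ splits. If $k$ is not a degree of any admissible shape, then $H_k(Y(\p^\ell);\Q)=0$. Otherwise, let $\alpha_k$ be the largest $\alpha(\De)$ among admissible shapes having $k$ as a degree. Then for every sufficiently small tame level,
\[\dim H_k(Y(\p^\ell);\Q)=\vol(Y(\p^\ell))^{\frac{\alpha_k}{\dim G}+o(1)}.\]
The upper bound holds for every tame level.
\end{mainthm}

For orthogonal Shimura varieties the maximum has a closed form.

\begin{cor}\label{cor:shimura}
In Theorem \ref{thm:compact}, suppose that $V$ has signature $(2,m)$ at one real place, with $m\ge3$, and is definite at the others. Then
\[\frac{\alpha_k}{\dim G}=\begin{cases}\dfrac{k}{m+1}&\text{for even }k<m,\\[3mm]\dfrac{k^2+k+4}{(m+1)(m+2)}&\text{for odd }k\text{ with }m/2<k<m.\end{cases}\]
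\end{cor}

Next we turn to the noncompact orthogonal family of \cite{ST}. Fix an even integer $n\ge4$, and let $Q_n$ be the even unimodular form of signature $(n,n)$. Write $Y(M)$ for the locally symmetric space of the principal congruence subgroup of level $M$ in $\SO(Q_n;\Z)$. For shapes of type D, define
\[\delta(\De)=\fl{r^2/2}+\sum\fl{d_i^2/4},\qquad \beta_k=\max\{\alpha(\De):\delta(\De)\ge n^2/2-k\}.\]

\begin{mainthm}\label{thm:split}
For each sufficiently large prime $p$ there is an integer $M$, prime to $p$, such that for every $k\ge0$,
\[\sum_{i\le k}\dim H_i(Y(Mp^\ell);\Q)=\vol(Y(Mp^\ell))^{\frac{\beta_k}{n(2n-1)}+o(1)}.\]
The upper bound holds for every $M$ prime to $p$.
\end{mainthm}

\begin{mainthm}\label{thm:levelone}
Let $p\equiv3\pmod4$ be a sufficiently large prime. For $1\le j\le n-2$ and $k=nj-\fl{j^2/2}$,
\[\dim H_k(Y(p^\ell);\Q)=\vol(Y(p^\ell))^{\frac{2j}{2n-1}+o(1)}.\]
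\end{mainthm}

The degrees in Theorem \ref{thm:levelone} run from the rank $n$ up to two less than the middle dimension. In degree $n$ the exponent is $\frac2{2n-1}$, roughly twice the lower bound $\frac{n-1-\ep}{n^2}$ of \cite[Thm.\ 2]{ST}.

\begin{rmk}
The use of endoscopy for Problem \ref{prob} is due to Marshall \cite{Ma}. It was developed for unitary groups by Marshall--Shin \cite{MS}, Gerbelli-Gauthier \cite{GG}, and Dalal--Gerbelli-Gauthier \cite{DG}. From these papers we take the strategy of sorting Arthur parameters by shape and estimating separately their number and their size. For forms of $\SO_5$, upper bounds were proved by Evra--Gerbelli-Gauthier--Gustafsson \cite{EGG}. For orthogonal groups of higher rank, Cossutta--Marshall \cite{CM} found the growth of cohomology constructed by theta lifting, and Bergeron--Millson--M\oe glin \cite{BMM} showed that theta lifts exhaust certain summands in low degree.
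\end{rmk}

\begin{rmk}
We do not solve Problem \ref{prob} for $\SL_{n+1}$. There one must count cusp forms that are not self-dual, and we do not improve on the bound of Calegari--Emerton \cite{CE}. The same forms enter the Eisenstein cohomology of $\SO(Q_n)$. Theorem \ref{thm:split} determines the growth of an individual Betti number only in the degrees where $\beta_k$ jumps.
\end{rmk}

\paragraph{About the proofs.}
At level $\p^\ell$ there are about $q^{\ell c(\De)}$ Arthur parameters of shape $\De$. The main step is to show that each contributes at most $q^{\ell(u(\De)+\ep)}$ classes, uniformly in the parameter (Theorem \ref{thm:local}). For unitary groups at a split prime this is a statement about $\GL_N$. In our setting it concerns packets of a classical group, which may contain very ramified supercuspidal representations.

To return to $\GL_N$, we attach to a local parameter $\psi$ a second parameter $\psi'$ with two properties. The packet of $\psi\oplus\psi'$ is parabolically induced, so its size can be bounded above. The packet of $\psi'$ has a member with a large wavefront set, so its size can be bounded below. An endoscopic character identity then bounds the packet of $\psi$ by the quotient. For $\SO(Q_n)$ we also show that every Eisenstein contribution is dominated by a square-integrable one of no larger degree.

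We rely on Arthur's classification \cite{Ar3}, whose remaining inputs are supplied by \cite{AGI,HD}.

\paragraph{Organization.}
Section \ref{sec:arthur} recalls the classification, and \S\ref{sec:local} proves the local bound. Sections \ref{sec:upper} and \ref{sec:lower} treat the discrete spectrum, and \S\ref{sec:eis} treats Eisenstein cohomology. The main theorems are deduced in \S\ref{sec:counting}.

\section{Arthur parameters and cohomology}\label{sec:arthur}

Implied constants may depend on the groups, the coefficients, $\p$, the tame level, and $\ep>0$. They never depend on $\ell$ or on a varying representation. For even orthogonal groups, representations are taken up to conjugacy by the full orthogonal group at each place, and test functions are symmetrized accordingly. We write $[d]$ for the irreducible $d$-dimensional representation of $\SL_2$, and $N$ for the dimension of the standard representation of $\widehat G$.

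\subsection{Local parameters}

Let $G$ be a quasi-split special orthogonal or symplectic group over a local field. A parameter of $G$ is an $N$-dimensional representation $\psi=\bigoplus_d\phi_d\boxtimes[d]$ that factors through ${}^LG$, where each $\phi_d$ is a representation of the Weil--Deligne group. It has \emph{shape} $\De$ if $\dim\phi_d=n_d$ for all $d$. Let $\pi_\psi$ be the associated representation of $\GL_N$, and let $s_\psi$ be the image of $-1\in\SL_2$.

Arthur \cite[Thms.\ 1.5.1 and 2.2.1]{Ar3} defines a finite multiset $\Pi_\psi$ of representations. Each $\pi\in\Pi_\psi$ carries a sign character $\pair{\cdot,\pi}$ of the centralizer of $\psi$, trivial on the center of $\widehat G$. The distribution
\[f(\psi)=\sum_{\pi\in\Pi_\psi}\pair{s_\psi,\pi}\tr\pi(f)\]
is stable and has the following properties.
\begin{itemize}
\item[(P1)] Every $f$ is the transfer of a function $\tilde f$ on twisted $\GL_N$, and $f(\psi)$ is the twisted trace of $\tilde f$ on $\pi_\psi$.
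\item[(P2)] Suppose $\psi=\psi_1\oplus\psi_2$ is the eigenspace decomposition of an involution $s\in\widehat G$, with endoscopic group $H$. Then the transfer $f^H$ satisfies
\[f^H(\psi_1\times\psi_2)=\sum_{\pi\in\Pi_\psi}\pair{s_\psi s,\pi}\tr\pi(f).\]
\item[(P3)] If $\psi$ factors through a Levi subgroup, then $f(\psi)$ is obtained by parabolic induction.
\end{itemize}
In type C the odd-dimensional summand in (P2) must be twisted by its determinant; we suppress this. Packets of unbounded parameters are defined by parabolic induction from bounded ones.

\subsection{The stable trace formula}

Now let $G$ be either a group as in Theorem \ref{thm:compact} or any quasi-split special orthogonal or symplectic group over $F$. Let $G^*$ be its quasi-split inner form, and fix an irreducible algebraic representation $E$ of $G_\infty$.

A discrete global parameter is a sum $\psi=\boxplus_i\,\tau_i[d_i]$ of distinct terms. Each $\tau_i$ is a self-dual cuspidal representation of a general linear group, which is orthogonal or symplectic according to the type of $d_i$. The determinant of $\psi$ is the discriminant character $\eta_G$ in type D, and is trivial otherwise. We consider only those $\psi$ whose infinitesimal character is that of $E^\vee$. Let $L^2_\psi$ be the part of the discrete spectrum of $G$ with this infinitesimal character and with the Satake parameters of $\psi$ at almost all places.

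\begin{prop}[Arthur]\label{prop:stable}
The spaces $L^2_\psi$ exhaust the discrete spectrum with the given infinitesimal character, and
\begin{equation}\label{eqn:stable}
\tr(f\mid L^2_\psi)=\sum_{\psi=\psi_1\boxplus\psi_2}\kappa(\psi_1,\psi_2)\,f^H(\psi_1\times\psi_2).
\end{equation}
The sum is over the unordered decompositions that define an elliptic endoscopic group $H$, including the trivial one with $H=G^*$. The coefficients satisfy $2^{-N}\le|\kappa|\le2$.
\end{prop}

For quasi-split $G$ this is \cite[Thm.\ 1.5.2]{Ar3} combined with (P2). For anisotropic $G$, one stabilizes the trace formula \cite{Ar2}, separates infinitesimal characters and Satake parameters \cite[\S3.3--3.4]{Ar3}, and applies the stable multiplicity formula \cite[Thm.\ 4.1.2]{Ar3} to each $H$. Only discrete parameters occur, because the infinitesimal character is regular and $G_\infty$ has discrete series. This is the computation of \cite[\S4]{Ta}. Formula (\ref{eqn:stable}) involves packets of the groups $H$ only, so it does not require $G$ to be quasi-split at the finite places.

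\subsection{Real places}\label{sec:real}

Let $v$ be real. Each $\tau_{i,v}$ is generic and unitary, and its exponents lie in $\frac12\Z$, so it is tempered. Regularity then forces the summands of $\psi_v$ of the form $(\text{character})\boxtimes[d]$ to make up a partition $\lambda_r$, or $(1,1)$ in type D. Hence $\psi$ has a shape $\De$.

The distribution $f_v\mapsto f^H_v(\psi_1\times\psi_2)$ is a combination, with coefficients of absolute value one, of the characters in the Adams--Johnson packet of $\psi_v$; see \cite{AJ,AMR,MR} and \cite[\S3.2]{Ta}. This packet consists of the cohomologically induced modules $A_{\mf q}$, where $\mf q$ runs over the $\theta$-stable parabolic subalgebras in one $G(\C)$-conjugacy class. Their Levi subgroups have shape $\De$. (If $G$ has no discrete series, one factor $\U(1)$ may be replaced by $\SO(1,1)$.) Let $K_\infty^\circ$ be the identity component of a maximal compact subgroup. By \cite{VZ}, for the modules of $G_\infty^\circ$,
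\begin{equation}\label{eqn:VZ}
H^k(\mf g,K^\circ_\infty;A_{\mf q}\otimes E)\cong H^{k-R}(X_L^\vee;\C).
\end{equation}

When $E$ is trivial, the conjugacy class is read off as follows. A parabolic of shape $\De$ cuts the coordinates of the half-sum of positive roots into consecutive strings of lengths $d_i$, in some order, followed by a string of length $r$. It corresponds to $\psi_v$ when, for each $d$, the infinitesimal character of $\phi_d$ consists of the midpoints of the strings with $d_i=d$, their negatives, and an extra $0$ if $n_d$ is odd.

We write
\[H^k_\psi(\ell)=H^k(\mf g,K_\infty^\circ;L^2_\psi\otimes E)^{K^\p K_\ell}.\]

\section{Size of local Arthur packets}\label{sec:local}

In this section all groups are over $F_\p$, and $\p$ lies outside a finite set that depends only on $F$ and the rank.

\begin{thm}\label{thm:local}
Let $G$ be a split special orthogonal or symplectic group. Uniformly for parameters $\psi$ of shape $\De$ and for $\ell\ge1$,
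\[\sum_{\pi\in\Pi_\psi}\dim\pi^{K_\ell}\ll q^{\ell(u(\De)+\ep)}.\]
\end{thm}

Near the identity, the character of an irreducible representation $\pi$ is a combination $\sum c_{\ca O}(\pi)\hat\mu_{\ca O}$ of Fourier transforms of nilpotent orbital integrals \cite{HC}. Let $d(\pi)$ be half the largest dimension of an orbit with $c_{\ca O}(\pi)\ne0$. We use three known facts.
\begin{itemize}
\item[(F1)] The expansion is valid on $K_\ell$ when $\ell>\dep\pi$ \cite{DeB}. Its nonzero coefficients at orbits of dimension $2d(\pi)$ are positive integers \cite{MW1}.
\item[(F2)] If $\pi\in\Pi_\psi$, then $\dep\pi\le\dep\psi$. For split groups, also $\dep\psi\le\dep\pi+O(1)$. For tempered packets this is due to Ganapathy--Varma \cite[\S8.2 and Cor.\ 10.6.4]{GV}. The general case follows, because parabolic induction preserves depth \cite{MP} and the Langlands parameter of $\pi$ agrees with $\psi$ on inertia \cite[\S4.1]{Mo}.
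\item[(F3)] For irreducible representations of $\GL_N$ one has $\dim\pi^{K_\ell}\ll q^{\ell(d(\pi)+\ep)}$, uniformly in $\pi$ \cite{DGM}. If $\psi$ is bounded with partition $\lambda$, then the wavefront orbit of $\pi_\psi$ has the transposed partition $\lambda^t$, and the corresponding space of degenerate Whittaker functionals is a line \cite[\S II.2]{MW1}. In particular $d(\pi_\psi)=\binom N2-\sum_{x\in\lambda}\binom x2$.
\end{itemize}
Also, for a parabolic subgroup $P=MU$ of a split group, the Iwasawa decomposition gives
\begin{equation}\label{eqn:induction}
\dim(\Ind_P^G\sigma)^{K_\ell}=|(G/P)(\ca O/\p^\ell)|\cdot\dim\sigma^{K_\ell\cap M}\asymp q^{\ell\dim U}\dim\sigma^{K_\ell\cap M}.
\end{equation}

\subsection{Lower bounds}

In the next lemma the group may be $\GL_N$ or any quasi-split classical group, and $K_\ell$ is the Moy--Prasad filtration at a fixed special vertex.

\begin{lem}\label{lem:polynomial}
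Let $\nu$ be the number of positive roots. If $\pi$ is irreducible of depth less than $\ell$, then $\dim\pi^{K_{\ell+2\nu}}\gg q^{\ell d(\pi)}$, uniformly in $\pi$.
\end{lem}

\begin{proof}
Let $\ca L_\ell$ be the lattice dual to the Lie lattice of $K_\ell$. By (F1) and the homogeneity of the measures $\mu_{\ca O}$, for each $i\ge0$ we have
\[\dim\pi^{K_{\ell+2i}}=\sum_{\ca O}c_{\ca O}(\pi)\,\mu_{\ca O}(\ca L_\ell)\,q^{i\dim\ca O},\qquad \mu_{\ca O}(\ca L_\ell)\asymp q^{\ell\dim\ca O/2}.\]
This is a polynomial in $q^{2i}$ of degree $d(\pi)\le\nu$, and its leading coefficient is $\gg q^{\ell d(\pi)}$. By Lagrange interpolation, one of its values at $i=0,\dots,\nu$ is $\gg q^{\ell d(\pi)}$. The value at $i=\nu$ is the largest of these.
\end{proof}

The next lemma follows the method used by Atobe--Ciubotaru \cite{AC} to study wavefront sets of packets. We include the short argument needed here.

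\begin{lem}\label{lem:large}
Let $G$ be a split special orthogonal group, and let $\psi$ be a bounded parameter whose shape $\De$ has $r=0$. Then some $\pi\in\Pi_\psi$ has $d(\pi)\ge u(\De)$.
\end{lem}

\begin{proof}
Here $N$ is even. Let $\vartheta$ be the pinned involution of $\GL_N$, whose fixed group is $\Sp_N$. Near $\vartheta$, the twisted character of $\pi_\psi$ has an expansion indexed by the nilpotent orbits of $\mf{sp}_N$.

Every multiplicity in $\lambda=\lambda(\De)$ is even, so every part of $\lambda^t$ is even. Hence $\mf{sp}_N$ contains an orbit $\ca O$ with partition $\lambda^t$. It is a Richardson orbit for the Levi subgroup $\prod\GL_{d_i}$, so its codimension in the nilpotent cone is $2\nu(\De)$. For an orbit contained in the wavefront orbit of $\pi_\psi$, the theorem of Konno and Varma \cite[Thm.\ 4.1]{Ko}, \cite[Thm.\ 4.1]{Va} identifies the twisted coefficient with the trace of $\vartheta$ on the degenerate Whittaker functionals. These form a line by (F3), so the coefficient at $\ca O$ is nonzero.

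Multiply all characters by the square root of the Weyl discriminant. The normalized twisted character at $\exp(Z)\vartheta$, for small regular $Z\in\mf{sp}_N$, is then a finite sum of homogeneous functions of $Z$. The $\hat\mu_{\ca O}$ are linearly independent, so the component of degree $\nu(\De)$ is nonzero at some $Z$.

By (P1), the value at $\exp(t^2Z)\vartheta$ is a bounded combination of the normalized characters of the $\pi\in\Pi_\psi$ at the norms of this element. Up to a central sign, the norms are $\exp(2t^2Z')$ for finitely many fixed $Z'\in\mf g$. There the normalized character of $\pi$ is $O(|t^2|^{\nu(G)-d(\pi)})$ as $t\to0$. Therefore $\nu(G)-d(\pi)\le\nu(\De)$ for some $\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

For a parameter $\psi$ of a split group $G$, put
\[D_\psi(\ell)=q^{-\ell\nu(G)}\sum_{\pi\in\Pi_\psi}\dim\pi^{K_\ell}.\]
We must show that $D_\psi(\ell)\ll q^{-\ell(\nu(\De)-\ep)}$.

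Call $\psi$ \emph{pure} if all the $d$ with $\phi_d\ne0$ have the same parity. In general write $\psi=\psi^{\rm odd}\oplus\psi^{\rm ev}$ according to the parity of $d$. Both summands have trivial determinant, so both are parameters of split groups. The device behind part (i) below, taking $s=s_\psi$, appears in \cite{GG}.

\begin{lem}\label{lem:product}
\emph{(i)} $D_\psi(\ell)\asymp D_{\psi^{\rm odd}}(\ell)\,D_{\psi^{\rm ev}}(\ell)$.

\emph{(ii)} If $\psi=\psi_1\oplus\psi_2$ as in \emph{(P2)}, with $\psi_1,\psi_2$ pure and of trivial determinant, then $D_{\psi_1}(\ell)\,D_{\psi_2}(\ell)\ll D_\psi(\ell)$.
\end{lem}

\begin{proof}
Let $e_\ell$ be the idempotent of $K_\ell$. If $\psi_i$ is a pure parameter of $H_i$, then $s_{\psi_i}$ is central, so $e_\ell(\psi_i)=q^{\ell\nu(H_i)}D_{\psi_i}(\ell)$. By Ferrari's rescaling of the fundamental lemma \cite[Thm.\ 3.2.3]{Fe}, the transfer of $e_\ell$ to the split group $H=H_1\times H_2$ is a multiple of the idempotent $e_\ell$ of $H$. The factor has absolute value $\asymp q^{\ell(\nu(G)-\nu(H))}$. So (P2) gives
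\[D_{\psi_1}(\ell)\,D_{\psi_2}(\ell)\asymp q^{-\ell\nu(G)}\Big|\sum_{\pi\in\Pi_\psi}\pair{s_\psi s,\pi}\dim\pi^{K_\ell}\Big|.\]
This implies (ii). For (i) take $s=s_\psi$, which makes every sign positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By (\ref{eqn:induction}), unramified twists on a Levi subgroup do not change $D_\psi$, so we may assume that $\psi$ is bounded. The shapes of $\psi^{\rm odd}$ and $\psi^{\rm ev}$ have values of $\nu$ that add up to $\nu(\De)$. By Lemma \ref{lem:product}(i) we may therefore assume that $\psi$ is pure. We may also assume that $D_\psi(\ell)\ne0$, and then $\dep\psi\le\ell+O(1)$ by (F2).

Let $\psi_r=\bigoplus_{x\in\lambda_r}1\boxtimes[x]$ be the parameter of the trivial representation of $G_r$, and define
\[\psi'=\psi\oplus\psi_r,\qquad A=\sum_i\binom{d_i}2,\qquad T=\sum_{x\in\lambda_r}\binom x2.\]

\paragraph{Size of the packet of $\psi'$.}
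The parameter $\psi'$ is pure, has the same depth as $\psi$, and has only even multiplicities in its partition. So it is a parameter of a split special orthogonal group, and its shape has $r=0$ and $\nu=A+T$. By Lemma \ref{lem:large}, (F2), and Lemma \ref{lem:polynomial}, there is a constant $C$ such that at $\ell'=\ell+C$,
\begin{equation}\label{eqn:partner}
D_{\psi'}(\ell')\gg q^{-\ell(A+T)}.
\end{equation}

\paragraph{Size of the packet of $\psi\oplus\psi'$.}
The pure parameter $\psi\oplus\psi'=\psi\oplus\psi\oplus\psi_r$ belongs to a split group of the same type as $G$. It factors through the Levi subgroup $\GL_N\times G_r$. By (P3), its stable distribution is the character of $\Ind(\pi_\psi\otimes1)$. Since $d(\pi_\psi)=\binom N2-2A-T$, (\ref{eqn:induction}) and (F3) give
\begin{equation}\label{eqn:double}
D_{\psi\oplus\psi'}(\ell')\ll q^{-\ell(\nu(G_r)+2A+T-\ep)}.
\end{equation}

Now apply Lemma \ref{lem:product}(ii), and divide (\ref{eqn:double}) by (\ref{eqn:partner}):
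\[D_\psi(\ell)\ll D_\psi(\ell')\ll\frac{D_{\psi\oplus\psi'}(\ell')}{D_{\psi'}(\ell')}\ll q^{-\ell(\nu(G_r)+A-\ep)}=q^{-\ell(\nu(\De)-\ep)}.\qedhere\]
\end{proof}

\section{Upper bounds in the discrete spectrum}\label{sec:upper}

A self-dual cuspidal representation $\tau$ is a parameter of a unique quasi-split group $H_\tau$, after twisting by its central character if its degree is odd. We write $B_H$ for a Borel subgroup of $H$.

\begin{lem}\label{lem:count}
Fix a finite set $S$ of finite places not containing $\p$. Consider cuspidal representations $\tau$ that are unramified outside $S\cup\{\p\}$, of bounded depth at $S$, and of depth at most $\ell$ at $\p$.
\begin{itemize}
\item[(i)] The number of self-dual $\tau$ with a given dual group $\widehat H_\tau$ and a given infinitesimal character, regular algebraic for $H_\tau$, is $\ll q^{\ell\dim B_{H_\tau}}$.
\item[(ii)] The number of $\tau$ on $\GL_a$ with a given regular algebraic infinitesimal character is $\ll q^{\ell a(a+1)/2}$.
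\end{itemize}
\end{lem}

\begin{proof}
In (i) there are finitely many possible central characters, so we may fix $H=H_\tau$. By \cite[Thm.\ 1.5.2]{Ar3}, every member $\pi$ of the global packet of $\tau$ occurs in the discrete spectrum of $H$.

Choose $\pi$ unramified outside $S\cup\{\p\}$ and generic at $\p$. At $v\in S$ the parameters $\tau_v$ lie in finitely many inertial classes. So $\pi_v$ comes by induction from an unramified twist of one of finitely many discrete series, and it has a vector fixed by an open subgroup independent of $\tau$. By (F2) and Lemma \ref{lem:polynomial}, $\dim\pi_\p^{K_{\ell+C}}\gg q^{\ell\nu(H)}$ for a constant $C$.

The representation $\pi_\infty$ is tempered and cohomological. Hence $\pi$ is cuspidal \cite{Wa}, and its cohomology injects into that of the adelic locally symmetric space of $H$, with fixed coefficients. At level $K_{\ell+C}$ this space is homotopy equivalent to a cover of degree $\asymp q^{\ell\dim H}$ of a fixed finite complex. Its cohomology therefore has dimension $\ll q^{\ell\dim H}$. Since $\dim H-\nu(H)=\dim B_H$, this proves (i). Part (ii) is the same argument with $H=\GL_a$ and $\pi=\tau$.
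\end{proof}

\begin{prop}\label{prop:upper}
Let $G$ and $E$ be as in Proposition \ref{prop:stable}, with $G$ split at $\p$.
\begin{itemize}
\item[(i)] If $\psi$ has shape $\De$, then $\dim H^*_\psi(\ell)\ll q^{\ell(u(\De)+\ep)}$. The archimedean representations that contribute lie in the Adams--Johnson packet of $\psi$.
\item[(ii)] The number of $\psi=\boxplus\,\tau_i[d_i]$ with $H^*_\psi(\ell)\ne0$ and with given $d_i$ and $\widehat H_{\tau_i}$ is $\ll q^{\ell\sum\dim B_{H_{\tau_i}}}$. The exponent $\sum\dim B_{H_{\tau_i}}$ is at most $c(\De)$.
\item[(iii)] For $G$ as in Theorem \ref{thm:compact}, $L^2_\psi=0$ unless $\De$ is admissible.
\end{itemize}
In particular, the parameters of shape $\De$ contribute $\ll q^{\ell(\alpha(\De)+\ep)}$ classes in total.
\end{prop}

\begin{proof}
After shrinking $K^\p$, assume that it is a product of symmetric local factors, hyperspecial outside a finite set $S$. In (\ref{eqn:stable}) take $f_\infty$ arbitrary, and at the finite places take the idempotent of $K^\p K_\ell$. Consider the local factors of one term.

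At a finite place outside $S\cup\{\p\}$, the fundamental lemma shows that the factor vanishes unless $\psi_v$ is unramified, in which case it has absolute value one.

At $v\in S$ there are finitely many local endoscopic groups. By (P1), the factor is the twisted trace of one of finitely many functions on an irreducible unitary representation of a product of two general linear groups. It is bounded, by Bernstein's uniform admissibility. It vanishes unless $\psi_v$ has bounded depth.

At $\p$, property (P2) and Theorem \ref{thm:local} bound the factor by $O(q^{\ell(u(\De)+\ep)})$. By (F2) it vanishes unless $\dep\psi_\p\le\ell+O(1)$.

Now (i) follows from \S\ref{sec:real} and the linear independence of characters of $G_\infty$. The count in (ii) follows from Lemma \ref{lem:count}, as each $\tau_i$ has finitely many possible infinitesimal characters. The last assertion of (ii) holds because $\prod\widehat H_{\tau_i}$ lies in the centralizer of $\psi(\SL_2)$.

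For (iii), a parameter with only even $d_i$ has trivial determinant, so it requires $\eta_G=1$. Suppose instead that $\De=(0;n)$ with $n$ odd, and that $G$ is not quasi-split at a finite place $v$. Then $\eta_{G,v}=1$ and $V_v$ has Witt index $n-2$. Here $\psi=\tau[n]$, the only term of (\ref{eqn:stable}) has $H=G^*$, and $\psi_v$ factors through the Levi subgroup $\GL_n$. No maximal torus of this subgroup transfers to $G(F_v)$, so the factor at $v$ vanishes by (P3).
\end{proof}

\section{Construction of square-integrable classes}\label{sec:lower}

\subsection{Cusp forms with prescribed local components}

\begin{lem}\label{lem:many}
Let $H$ be a quasi-split special orthogonal or symplectic group over $F$ with discrete series at the real places. Assume that $H$ is split at $\p$ and unramified outside a finite set $S\not\ni\p$. Fix a regular algebraic infinitesimal character. For each $v\in S$ at which $H$ is not a split torus, fix a discrete Langlands parameter $\phi_v$.

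Then for large $\ell$ there are $\gg q^{\ell(\dim B_H-\ep)}$ cuspidal parameters $\tau$ of $H$ with this infinitesimal character such that:
\begin{itemize}
\item[(a)] $\tau_v=\phi_v$ wherever $\phi_v$ was chosen, and $\tau_v$ is unramified at all other finite $v\ne\p$;
\item[(b)] $\tau_\p$ is a sum of pairs $\chi\oplus\chi^{-1}$ of characters trivial on $1+\p^\ell$, together with the trivial character if $H$ is symplectic.
\end{itemize}
\end{lem}

\begin{proof}
Define $f=\prod f_v$ on $H(\A_f)$ as follows. Where $\phi_v$ was chosen, $f_v$ is a pseudo-coefficient of a member of its packet. At the other places $v\neq\p$, it is the unit of the spherical Hecke algebra. At $\p$, it is the idempotent of a character $\xi$ of $K_{\ell-1}/K_\ell$. We take $\xi$ to be defined by an element of the split Cartan subalgebra over $\mathbb F_q$ with distinct eigenvalues in the standard representation.

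By \cite[\S4]{MP}, the $\xi$-isotypic vectors of an admissible representation inject into its Jacquet module along the Borel subgroup. So an irreducible representation containing $\xi$ is a constituent of a principal series whose character extends $\xi$. Its parameter is then as in (b).

Apply Arthur's formula \cite[Thm.\ 6.1]{Ar1} for the $L^2$-Lefschetz number
\[\ca L(f)=\sum_\psi\sum_i(-1)^i\tr\big(f\mid H^i_\psi(\ell)\big).\]
It expresses $\ca L(f)$ as a sum over Levi subgroups $M$ and semisimple classes of $M(F)$, and the classes that contribute lie in a finite set independent of $\ell$. For large $\ell$, only the identity among them is conjugate into $K_{\ell-1}$. The term with $M=H$ is a nonzero constant times $f(1)\asymp q^{\ell\dim H}$. For a proper parabolic $MU$, the term is a constant times an integral of $f$ over $U$, and so it is $O(q^{\ell(\dim H-\dim U)})$. Hence $|\ca L(f)|\gg q^{\ell\dim H}$.

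The operator norm of $f$ is bounded. By Proposition \ref{prop:upper}(i), each $\psi$ contributes $\ll q^{\ell(\nu(H)+\ep)}$. If $\psi$ is not a single cuspidal representation, then $\prod\widehat H_{\tau_i}$ is a proper connected reductive subgroup of $\widehat H$. By Proposition \ref{prop:upper}(ii), only $O(q^{\ell(\dim B_H-1)})$ such $\psi$ contribute. So $\gg q^{\ell(\dim B_H-\ep)}$ cuspidal $\tau$ contribute.

The local packets of a cuspidal $\tau$ consist of tempered or fully induced representations. Among these, a pseudo-coefficient has nonzero trace only on its own discrete series. Thus every contributing $\tau$ satisfies (a) and (b).
\end{proof}

\subsection{Realizing an admissible shape}

\begin{prop}\label{prop:lower}
Let $G$ be as in Theorem \ref{thm:compact}, or let $G=\SO(Q_n)$, and take $E$ trivial. Let $k$ be a degree of an admissible shape $\De$. Then for a suitable tame level and all large $\ell$,
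\[\sum_\psi\dim H^k_\psi(\ell)\gg q^{\ell(\alpha(\De)-\ep)}.\]
If $G=\SO(Q_n)$ and $\De=(r;1,\dots,1)$ with $r\ge2$, one can take $K^p=\prod_{v\ne p}G(\Z_v)$.
\end{prop}

\begin{proof}
We use parameters $\psi=\boxplus_d\,\tau_d[d]$ with $\tau_d$ cuspidal of degree $n_d$. Let $S_0$ be the set of finite places at which $G$ is not quasi-split.

\paragraph{Choice of determinants.}
For each orthogonal $d$ with $n_d>0$, we choose a quadratic Hecke character $\eta_d$ that is trivial at $\p$. If $n_d$ is even, we require $\eta_{d,v}=\operatorname{sgn}^{n_d/2}$ at the real places. In types C and D we require $\prod\eta_d$ to be $1$ and $\eta_G$, respectively. If $n_d=2$, we also ask that $\eta_d$ be nontrivial at each place of $S_0$.

In type B, or if some $n_d$ is odd, weak approximation allows all of this. The remaining case is type D with $r=0$. There the conditions at the real places are consistent, because $\eta_{G,v}=\operatorname{sgn}^n$.
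\begin{itemize}
\item If no orthogonal $d$ occurs, then $\eta_G=1$ by admissibility.
\item If at least two occur, the conditions at $v\in S_0$ can be met because $F_v^\times/F_v^{\times2}$ has order at least four.
\item If exactly one occurs, we must take $\eta_d=\eta_G$, and we drop the condition at $S_0$.
\end{itemize}

By Chebotarev's theorem there is a finite place $w\ne\p$ at which every $\eta_d$ with $n_d=2$ is nontrivial, since all of them are nontrivial on a complex conjugation. Let $S$ consist of $w$, $S_0$, and the places where $G$ or some $\eta_d$ ramifies. Let $H_d$ be the quasi-split group determined by $n_d$, the type of $d$, and $\eta_d$.

\paragraph{Choice of the $\tau_d$.}
Fix a $\theta$-stable parabolic $\mf q$ of shape $\De$ with cohomology in degree $k$. It determines infinitesimal characters for the $H_d$, as in \S\ref{sec:real}.

At each $v\in S$ where $H_d$ is not a split torus, choose a discrete parameter of $H_d$ that factors through the Weil group. One can take a sum of distinct dihedral representations, plus one quadratic character if $n_d$ is odd.

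Apply Lemma \ref{lem:many} to each $H_d$, and twist by $\eta_d$ when $n_d$ is odd. This gives $\gg q^{\ell(c(\De)-\ep)}$ parameters $\psi$ of $G^*$. It remains to prove that $\dim H^k_\psi(\ell)\gg q^{\ell u(\De)}$ for each of them, at a fixed tame level.

\paragraph{Choice of test functions at $S$.}
Let $v\in S$. The parameter $\psi_v$ factors through a Levi subgroup $M_v$ of $G^*$ that has one factor $\GL_d$ for each $d$ such that $H_d$ is a split torus at $v$. On these factors, $\psi_v$ gives unramified characters. On the classical factor it is independent of $\psi$, and it is obtained from a discrete Langlands parameter $\phi$ by exchanging the two copies of $\SL_2$.

The stable character on the classical factor is, up to sign, the Aubert dual of that of $\phi$ \cite[Appendix]{Xu}, \cite{AGI}. So the two agree up to sign on elliptic elements. The constant term in the local expansion for $\phi$ is a nonzero multiple of a sum of formal degrees \cite{HC}, and hence is nonzero. By homogeneity and the formula for induced characters, the stable character of $\psi_v$ is nonzero at some strongly regular $\gamma_v$ near $1$ that is elliptic in $M_v$. Its values near $\gamma_v$ do not depend on $\psi$.

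We claim that $\gamma_v$ transfers to $G(F_v)$. This is clear if $v\notin S_0$ or $M_v=G^*$. Otherwise we are in the third case above, and $M_v=\GL_d\times\SO_{2n-2d}$. Admissibility gives $d\ne n$, and the other parts are even, so $d\le n-2$. As $V_v$ has Witt index $n-2$, the group $M_v$ transfers to $G$, and so do its elliptic tori.

We can therefore fix $f_v$ on $G(F_v)$ such that $f_v^{G^*}(\psi_v)$ is a nonzero constant. At $w$ we have $M_w=G^*$, so $\gamma_w$ is elliptic. Choose $f_w$ supported on strongly regular elliptic elements, with orbital integrals that are constant on stable classes. Then all of its nontrivial $\kappa$-orbital integrals vanish, so we may take $f^H_w=0$ for every $H\ne G^*$.

\paragraph{Conclusion.}
At $\p$ take the idempotent of $K_\ell$, and at the remaining finite places take spherical units. Only the term $H=G^*$ survives in (\ref{eqn:stable}).

By (b) and (P3), the stable distribution of $\psi_\p$ is the character of a representation induced from a character of $\prod\GL_{d_i}\times G_r$ that is trivial at level $\ell$. By (\ref{eqn:induction}), the factor at $\p$ is $\asymp q^{\ell u(\De)}$.

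Now compare the coefficients of $A_{\mf q}$ on the two sides of (\ref{eqn:stable}). The finite part of $f$ has trace of absolute value $\gg q^{\ell u(\De)}$ on the multiplicity space of $A_{\mf q}$ in $L^2_\psi$. This operator has bounded norm, and its image is fixed by $K^\p K_\ell$ for a fixed $K^\p$. With (\ref{eqn:VZ}), this gives $\dim H^k_\psi(\ell)\gg q^{\ell u(\De)}$.

For the last assertion, take $\psi=\tau\boxplus1[2r-1]$, where $\tau$ is given by Lemma \ref{lem:many} for $H=\Sp_{2n-2r}$ and $S=\varnothing$. Both summands have odd dimension, so (\ref{eqn:stable}) has only the term $H=G^*$. No auxiliary place is needed.
\end{proof}

\section{Eisenstein cohomology of $\SO(Q_n)$}\label{sec:eis}

Let $G=\SO(Q_n)$. Let $\ca A$ be the space of automorphic forms of level $K^pK_\ell$ whose generalized infinitesimal character is that of the trivial representation. Let $\ca A_2\subset\ca A$ be the square-integrable forms. We abbreviate $(\mf g,K_\infty^\circ)$-cohomology to $H^k(\cdot)$. By Franke \cite[Thm.\ 18]{Fr}, $H^k(\ca A)$ is the cohomology of the adelic locally symmetric space.

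\begin{prop}\label{prop:eis}
For every $k$, both $H^k(\ca A_2)$ and $H^k(\ca A/\ca A_2)$ have dimension $\ll p^{\ell(\beta_k+\ep)}$. Moreover, the least degree of a shape $\De$ is $n^2/2-\delta(\De)$.
\end{prop}

\begin{proof}
A Levi subgroup of shape $\De$ has the form $\SO(2a_0,2b_0)\times\prod\U(a_i,b_i)$ with $\sum_{i\ge0}(a_i-b_i)=0$. It satisfies
\[\tfrac12\dim X_L=2a_0b_0+\sum_{i\ge1}a_ib_i\le\delta(\De),\]
with equality when $|a_i-b_i|\le1$ for all $i\ge0$. This can be arranged, since an even number of the integers $r,d_1,\dots,d_s$ are odd. That proves the last assertion. The bound for $\ca A_2$ now follows from Proposition \ref{prop:upper}.

By \cite[Thms.\ 14 and 19]{Fr}, $\dim H^k(\ca A/\ca A_2)$ is at most a constant times the sum of the quantities
\begin{equation}\label{eqn:franke}
\dim H^{k-l}(\mf m^1,K_M^\circ;\Pi_\infty\otimes E_\Lambda)\cdot\dim(\Ind_P^G\Pi_f)^{K^pK_\ell}.
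\end{equation}
The sum is over the following data.
\begin{itemize}
\item $P=MU$ is a proper standard parabolic subgroup, and $\mf m^1$ is the Lie algebra of $M$ modulo its split center.
\item $\Lambda$ is a Weyl conjugate of the half-sum of positive roots, antidominant for $M$. Its restriction $\mu$ to the split center of $M$ is nonnegative on the roots of $U$.
\item $\Pi$ is a discrete automorphic representation of $M$ with infinitesimal character $\Lambda-\mu$.
\end{itemize}
Here $E_\Lambda$ is the corresponding constituent in Kostant's theorem, and $l$ is the number of roots $\gamma$ of $U$ with $\pair{\Lambda,\gamma}>0$.

Write $M=\SO(n_0,n_0)\times\prod_{i\ge1}\GL_{m_i}$ with $n_0\ne1$, and write $\Pi=\bigotimes_{i\ge0}\Pi_i$. Let $\De_0$ be the shape of the parameter of $\Pi_0$. For $i\ge1$, \cite{MW2} gives $\Pi_i=\sigma_i[e_i]$, with $\sigma_i$ cuspidal on $\GL_{a_i}$ and $m_i=a_ie_i$. Let $\De$ be the shape obtained from $\De_0$ by adjoining $a_i$ parts equal to $e_i$, for each $i$. We show that these terms contribute $\ll p^{\ell(\alpha(\De)+\ep)}$, and that they occur only in degrees $k\ge n^2/2-\delta(\De)$. This will complete the proof.

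\paragraph{Size of the contribution.}
By (\ref{eqn:induction}), (F3), Lemma \ref{lem:count}(ii), and Proposition \ref{prop:upper}, the exponent is at most
\[\dim U+u(\De_0)+\sum_i\Big[\binom{m_i}2-a_i\binom{e_i}2\Big]+c(\De_0)+\sum_i\binom{a_i+1}2+\ep.\]
The first three terms add up to $u(\De)$. Adjoining $a$ equal parts to a shape increases $c$ by at least $a^2\ge\binom{a+1}2$. So the exponent is at most $\alpha(\De)+\ep$.

\paragraph{Degree of the contribution.}
Let $L_i$ be the $\theta$-stable Levi subgroup attached to $\Pi_{i,\infty}$. For $i\ge1$, it is the product of $\fl{a_i/2}$ copies of $\GL_{e_i}(\C)$ and, if $a_i$ is odd, one copy of $\GL_{e_i}(\R)$. The symmetric spaces of these factors have dimensions $e_i^2$ and $\binom{e_i+1}2$, counting the center. Since $n^2=\dim U+\dim X_M$, a nonzero term (\ref{eqn:franke}) has
\begin{equation}\label{eqn:degree}
n^2-2k\le\sum_{i\ge0}\dim X_{L_i}-\ca E,\qquad \ca E=2l-\dim U=\sum_{\gamma\text{ in }U}\operatorname{sign}\pair{\Lambda,\gamma}.
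\end{equation}
Let $\omega\in\{0,1\}$ be the parity of $n_0$. The orthogonal factor $\SO(a,b)$ of $L_0$ has $a\equiv b\equiv n_0\pmod2$. Hence $\dim X_{L_0}\le2\delta(\De_0)+\omega$. If $\omega=1$, then $\Lambda$ has a zero coordinate in the orthogonal block.

To bound $\ca E$ from below, let $\iota$ be the involution that reverses the coordinates in each $\GL_{m_i}$ and negates those of the orthogonal block. It permutes the roots of $U$, and $\Lambda+\iota\Lambda=2\mu$. So each $\iota$-orbit contributes a nonnegative amount to $\ca E$. It follows that $\ca E$ is at least the size of any $\iota$-stable set of roots on which $\Lambda$ is positive.

The coordinates of $\Lambda$ in the $i$th block form $a_i$ strings of $e_i$ consecutive integers, and $\iota$ permutes the strings. We use the following disjoint sets of roots, written in terms of coordinates $x,x'$.
\begin{itemize}
\item For two strings exchanged by $\iota$, take the $e_i^2$ roots $x+x'$ with one coordinate in each string. Their values fill an interval of integers with nonnegative midpoint. The interval avoids $0$ because $\Lambda$ is regular, so all values are positive.
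\item For a string preserved by $\iota$, take the $\binom{e_i}2$ roots $x+x'$ within it. They are positive for the same reason.
\item Let $z$ be the number of strings of length one preserved by $\iota$. Any two of them give two roots $x\pm x'$ of $U$. If $\omega=1$, each of them also gives two roots with the zero coordinate. On all these roots $\Lambda$ agrees with $\mu$, so it is positive.
\end{itemize}
Substituting in (\ref{eqn:degree}), we obtain
\[n^2-2k\le2\delta(\De_0)+\sum_{a_i\text{ odd},\ e_i\ge2}e_i+\big[\omega+z-z(z-1)-2\omega z\big].\]
The bracket is at most $1$, and $e\le2\fl{e^2/4}$ for $e\ge2$. So $n^2-2k\le2\delta(\De)+1$. The left side is even, and therefore $k\ge n^2/2-\delta(\De)$.
\end{proof}

\section{Counting homology classes}\label{sec:counting}

The preceding sections concern the adelic space
\[\ca Y_\ell=G(F)\bs G(\A)/K_\infty^\circ K^\p K_\ell.\]
By strong approximation for the simply connected cover, its components are the quotients of $X$ by the groups $G(F)\cap G_\infty^\circ\,gK^\p g^{-1}K_\ell$. Here $g$ runs over a finite subset of $G(\A_f^\p)$, independent of $\ell\ge1$, because $K_\ell$ has trivial spinor norm.

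One component covers $Y(\p^\ell)$, so upper bounds for $\ca Y_\ell$ pass to $Y(\p^\ell)$. Conversely, after the tame level is shrunk by a fixed amount, $Y(\p^\ell)$ covers every component of the original $\ca Y_\ell$. Betti numbers do not decrease in finite covers, so lower bounds pass to all sufficiently small tame levels.

We also use an estimate that follows directly from the definition of $c$. If $\De$ has $t$ parts equal to $1$ and $h$ larger parts, then
\begin{equation}\label{eqn:c}
c(\De)\le t(t+1)+h(h+1).
\end{equation}

\subsection{Compact case (Theorem \ref{thm:compact})}

By Matsushima's formula, $H^k(\ca Y_\ell;\C)=\bigoplus_\psi H^k_\psi(\ell)$. By Proposition \ref{prop:upper} and (\ref{eqn:VZ}), only admissible shapes having $k$ as a degree contribute, and their total is $\ll q^{\ell(\alpha_k+\ep)}$. Proposition \ref{prop:lower}, applied to a shape that attains $\alpha_k$, gives the matching lower bound. \qed

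\begin{proof}[Proof of Corollary \ref{cor:shimura}]
A Levi subgroup that contributes below degree $m$ has exactly one noncompact factor. If this factor is $\SO(2,m-2j)$, the degrees are the even integers from $2j$ to $2m-2j$. If it is $\U(1,d-1)$, they are the integers from $m+1-d$ to $m-1+d$ in steps of two.

Replacing the compact factors by copies of $\U(1)$ leaves the degrees unchanged. By (\ref{eqn:c}) it does not decrease $\alpha$. After this replacement the first family has $\alpha=(m+2)j$. The second has $\alpha=\binom{m+2-d}2+2$ if its degrees are odd, and one less if they are even.

For even $k<m$, the maximum is $(m+2)k/2$, attained at $j=k/2$. For odd $k$ with $m/2<k<m$, it is $\binom{k+1}2+2$, attained at $d=m+1-k$. These shapes are admissible, and $\dim G=\binom{m+2}2$.
\end{proof}

\subsection{$\SO(Q_n)$ case (Theorem \ref{thm:split})}\label{sec:split}

The upper bound follows from Proposition \ref{prop:eis}, since $\beta_k$ is nondecreasing in $k$.

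For the lower bound, replace $k$ by the least index with the same value of $\beta_k$. The case $k=0$ is trivial, so assume that $\beta_{k-1}\le\beta_k-1$. A shape attaining $\beta_k$ then has least degree exactly $k$. It is admissible, because $G$ is split. In the exact sequence
\[H^{k-1}(\ca A/\ca A_2)\to H^k(\ca A_2)\to H^k(\ca A),\]
the middle term has dimension $\gg p^{\ell(\beta_k-\ep)}$ for a suitable tame level, by Proposition \ref{prop:lower}. The first term has dimension $\ll p^{\ell(\beta_k-1+\ep)}$, by Proposition \ref{prop:eis}. Hence $\dim H^k(\ca Y_\ell;\C)\gg p^{\ell(\beta_k-\ep)}$. There are finitely many shapes, so one $M$ works for all $k$. \qed

\subsection{Prime-power level (Theorem \ref{thm:levelone})}

Fix $1\le j\le n-2$. Put $m=n-j$ and $f(x)=\fl{x^2/2}$, so that the degree in Theorem \ref{thm:levelone} is $k=n^2/2-f(m)$. The shape $(m;1,\dots,1)$ has $\delta=f(m)$ and
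\[\alpha=n(n-1)-m(m-1)+j(j+1)=2nj.\]

\begin{lem}\label{lem:optimal}
If $\delta(\De)\ge f(m)$, then $\alpha(\De)\le2nj$. The inequality is strict if $\delta(\De)>f(m)$.
\end{lem}

\begin{proof}
Let $t$ and $h$ be as in (\ref{eqn:c}), and let all sums run over the $h$ parts $d_i\ge2$. We have
\begin{equation}\label{eqn:gap}
2nj-\alpha(\De)=\big[\nu(\De)-m(m-1)\big]+\big[j(j+1)-c(\De)\big].
\end{equation}
If $r\ge m$, then $t+h\le j$ and both brackets are nonnegative. The first vanishes only if $r=m$ and $h=0$, in which case $\delta(\De)=f(m)$. So assume $r<m$. Then $h\ge1$. Put $e=j-t=r+\sum d_i-m$.

\emph{Case $1$: $e\ge h+1$.} The hypothesis gives $m^2-1\le r^2+\frac12\sum d_i^2$. Hence the first bracket in (\ref{eqn:gap}) is at least
\[-1+m-r-\tfrac12\sum d_i=-1+\tfrac12(m-r-e)\ge-\tfrac12(e+1).\]
By (\ref{eqn:c}), the second bracket is at least $e(e+1)-h(h+1)\ge2e$. Their sum is positive.

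\emph{Case $2$: $e\le h$.} Then $m\ge r+\sum(d_i-1)$. Let $y$ be the number of nonzero terms on the right. Since $f(a+b)\ge f(a)+f(b)+2$ for $a,b\ge1$,
\[\delta(\De)\ge f(m)\ge f(r)+\sum f(d_i-1)+2(y-1).\]
The difference $\fl{d^2/4}-f(d-1)$ is $1$ for $d=2$, is $0$ for $d=3,4$, and is negative for $d\ge5$. Using also $\delta(\De)\ge f(2)=2$, we find that $r=0$ and that only three cases remain.
\[\begin{array}{c|c|c}
\text{parts}\ge2&m&\dim G-\alpha(\De)\\\hline
(2,2)&2&8n-20\\
(3)&2&6n-7\\
(4)&3&8n-12
\end{array}\]
In each case $\delta(\De)=f(m)$. Since $n\ge4$, the last column is at least $(2m-1)n=\dim G-2nj$.
\end{proof}

By Lemma \ref{lem:optimal}, $\beta_k=2nj>\beta_{k-1}$. The argument of \S\ref{sec:split} therefore applies to the shape $(m;1,\dots,1)$. By the last assertion of Proposition \ref{prop:lower} it requires no auxiliary level, and it gives
\[\dim H^k(\ca Y_\ell;\C)=p^{\ell(2nj+o(1))}\qquad\text{for }K^p=\textstyle\prod_{v\ne p}G(\Z_v).\]
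The spinor norm identifies the set of components of $\ca Y_\ell$ with $\mathbb F_p^\times/\mathbb F_p^{\times2}$. The group $G(\Z_p)$ permutes these transitively, so they are isometric. Since $-1$ is not a square modulo $p$, the group $\Ga(p^\ell)$ lies in $G(\R)^\circ$, and $Y(p^\ell)$ is one of the two components. As $\vol(Y(p^\ell))\asymp p^{\ell n(2n-1)}$, Theorem \ref{thm:levelone} follows. \qed

\begin{thebibliography}{BMM}
\small

\bibitem[AJ]{AJ} J.~Adams and J.~Johnson, \emph{Endoscopic groups and packets of nontempered representations}, Compositio Math.\ 64 (1987).

\bibitem[AMR]{AMR} N.~Arancibia, C.~M\oe glin, and D.~Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann.\ Fac.\ Sci.\ Toulouse Math.\ 27 (2018).

\bibitem[Ar1]{Ar1} J.~Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent.\ Math.\ 97 (1989).

\bibitem[Ar2]{Ar2} J.~Arthur, \emph{A stable trace formula III}, Ann.\ of Math.\ 158 (2003).

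\bibitem[Ar3]{Ar3} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.

\bibitem[AC]{AC} H.~Atobe and D.~Ciubotaru, \emph{Endoscopic transfer and the wavefront upper bound conjecture}, arXiv:2602.22504.

\bibitem[AGI]{AGI} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[BMM]{BMM} N.~Bergeron, J.~Millson, and C.~M\oe glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, IMRN (2017).

\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann.\ of Math.\ 170 (2009).

\bibitem[CM]{CM} M.~Cossutta and S.~Marshall, \emph{Theta lifting and cohomology growth in $p$-adic towers}, IMRN (2013).

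\bibitem[DG]{DG} R.~Dalal and M.~Gerbelli-Gauthier, \emph{Statistics of cohomological automorphic representations on unitary groups via the endoscopic classification}, arXiv:2212.12138.

\bibitem[DGM]{DGM} R.~Dalal, M.~Gerbelli-Gauthier, and S.~Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $\GL_N$}, arXiv:2511.11063.

\bibitem[DeB]{DeB} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 35 (2002).

\bibitem[EGG]{EGG} S.~Evra, M.~Gerbelli-Gauthier, and H.~Gustafsson, \emph{The cohomological Sarnak--Xue density hypothesis for $\SO_5$}, arXiv:2309.12413.

\bibitem[Fe]{Fe} A.~Ferrari, \emph{Th\'eor\`eme de l'indice et formule des traces}, Manuscripta Math.\ 124 (2007).

\bibitem[Fr]{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 31 (1998).

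\bibitem[GV]{GV} R.~Ganapathy and S.~Varma, \emph{On the local Langlands correspondence for split classical groups over local function fields}, J.\ Inst.\ Math.\ Jussieu 16 (2017).

\bibitem[GG]{GG} M.~Gerbelli-Gauthier, \emph{Limit multiplicity for unitary groups and the stable trace formula}, arXiv:2105.09834.

\bibitem[HD]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, University Lecture Series 16, AMS, 1999.

\bibitem[Ko]{Ko} T.~Konno, \emph{Twisted endoscopy and the generic packet conjecture}, Israel J.\ Math.\ 129 (2002).

\bibitem[Ma]{Ma} S.~Marshall, \emph{Endoscopy and cohomology growth on $\U(3)$}, Compositio Math.\ 150 (2014).

\bibitem[MS]{MS} S.~Marshall and S.~W.~Shin, \emph{Endoscopy and cohomology of $\U(n,1)$}, arXiv:1804.05047.

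\bibitem[Mo]{Mo} C.~M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J.\ Lie Theory 19 (2009).

\bibitem[MR]{MR} C.~M\oe glin and D.~Renard, \emph{Sur les paquets d'Arthur des groupes classiques r\'eels}, J.\ Eur.\ Math.\ Soc.\ 22 (2020).

\bibitem[MW1]{MW1} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math.\ Z.\ 196 (1987).

\bibitem[MW2]{MW2} C.~M\oe glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 22 (1989).

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment.\ Math.\ Helv.\ 71 (1996).

\bibitem[ST]{ST} D.~Studenmund and B.~Tshishiku, \emph{Counting flat cycles in the homology of locally symmetric spaces}, arXiv:2206.11986.

\bibitem[Ta]{Ta} O.~Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J.\ Eur.\ Math.\ Soc.\ 21 (2019).

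\bibitem[Va]{Va} S.~Varma, \emph{On descent and the generic packet conjecture}, Forum Math.\ 29 (2017).

\bibitem[VZ]{VZ} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math.\ 53 (1984).

\bibitem[Wa]{Wa} N.~Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\bibitem[Xu]{Xu} B.~Xu, \emph{On M\oe glin's parametrization of Arthur packets for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$}, Canad.\ J.\ Math.\ 69 (2017).

\end{thebibliography}

\end{document}
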